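\documentclass[11pt]{amsart}
\usepackage{enumerate}
\usepackage{amssymb,amsmath}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\LL{{\mathbb L}}
\def\FF{{\mathcal F}}
\def\mm{{\mathfrak m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title[The number of soluble Thue equations]{An asymptotic formula for the number of \\ soluble Thue equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h$ be a nonzero integer and let $n\geq 14$. We show unconditionally that the number of integral binary forms of degree $n$ and height at most $X$ that represent $h$ is $cX^n+O(X^{n-1/100})$, with an explicit $c>0$. Thus, among the everywhere locally soluble Thue equations $F(x,y)=h$ of height at most $X$, the proportion obeying the integral Hasse principle has exact order $1/X$. Under the $abc$ inequality for number fields of bounded degree, the formula holds for all $n\geq 6$.
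\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $h$ be a nonzero integer. In this article we determine how often the \emph{Thue equation}
\begin{equation}\label{thue}
F(x,y)=h
\end{equation}
can be solved in integers, as $F$ runs over the integral binary forms of a given degree $n$. The forms are ordered by their \emph{height} $H(F)$, the largest absolute value of a coefficient.

Soluble equations are easy to write down. Of the roughly $(2X)^{n+1}$ forms of height at most $X$, roughly $(2X)^n$ have $F(1,0)=h$, and any other primitive vector may be used in place of $(1,0)$. In the opposite direction, Akhtari and Bhargava \cite[Theorem~1.2]{AB} proved for each $n\geq3$ that a positive proportion of forms are maximal and represent $h$ everywhere locally, but do not represent $h$ over $\Z$.

We show that the obvious constructions account for almost all soluble equations. For a primitive $v=(x,y)\in\Z^2$, let $\nu(v)$ be the $n$-dimensional volume of the central section of $[-1,1]^{n+1}$ orthogonal to $(x^n,x^{n-1}y,\dots,y^n)$, divided by the Euclidean length of that vector. Set
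\[
c_{n,h}=\frac{\#\{g\geq1: g^n\mid h\}}{\gcd(2,n)}\sum_{v\ \mathrm{primitive}}\nu(v),
\]
and let $S_h(n,X)$ be the number of integral binary $n$-ic forms of height at most $X$ for which \eqref{thue} has a solution in $\Z^2$.

\begin{thm}\label{main}
Let $h\neq0$ and $n\geq14$. Then
\begin{equation}\label{asymp}
S_h(n,X)=c_{n,h}X^n+O_{n,h}\bigl(X^{n-1/100}\bigr).
\end{equation}
\end{thm}

\noindent
By \cite{AB}, there are $\gg X^{n+1}$ maximal forms of height at most $X$ that represent $h$ everywhere locally. Hence a proportion $1-O(1/X)$ of them fail the integral Hasse principle. Among all everywhere locally soluble equations, the soluble ones have proportion $\asymp 1/X$.

The \emph{size} of $v=(x,y)$ is $|v|=\max(|x|,|y|)$. Theorem~\ref{main} rests on the following bound, in which no upper limit is placed on the size.

\begin{thm}\label{large}
Let $h\neq0$ and $n\geq14$. At most $O_{n,h}(X^{n-1/100})$ integral binary $n$-ic forms of height at most $X$ represent $h$ by a vector of size greater than $X^{n-2}$.
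\end{thm}

For smaller degrees we have only a conditional result. Its hypothesis is stated in Section~\ref{abcsec}.

\begin{thm}\label{cond}
If the $abc$ inequality holds for number fields of bounded degree, then \eqref{asymp} holds for all $h\ne0$ and all $n\geq6$.
\end{thm}

\noindent
We expect $S_h(n,X)\sim c_{n,h}X^n$ for every $n\geq3$, but we do not prove this for $n=3,4,5$, even conditionally.

Akhtari and Bhargava record the folk conjecture that $S_h(n,X)=o(X^{n+1})$. Theorem~\ref{main} goes beyond this by finding both the true exponent and the leading constant. The closest earlier work is that of Faye \cite{Faye}. She obtained the main term $c_{n,h}X^n$ for the forms having a solution of size at most $X^{n-1-\eps}$, showed that solutions of size at most $X^{n-\eps}$ occur with density zero, and proved a version of the folk conjecture on average over $h$. The constant $c_{n,h}$ and the treatment of small solutions in Section~\ref{prelim} are hers. The folk conjecture is also claimed in \cite{Claim}, but as explained in \cite[Remark~1.2]{Faye}, that argument does not appear to cover solutions much larger than $X$.

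The construction of \cite{AB} has been extended by Akhtari \cite{Akh} and Bengoechea \cite{Ben}. For even $n$, Bhargava's work on hyperelliptic curves \cite{Bha} bounds the upper density of the forms representing $1$ by a quantity that decays exponentially in $n$. Assuming the $abc$ conjecture, Dietmann and Marmon \cite{DM} treated diagonal Thue equations, and Chan and Koymans \cite{CK} counted elliptic curves by discriminant, a problem closely tied to cubic Thue equations.

The proof of Theorem~\ref{large} runs as follows. We divide the forms into $O(X^{n-2})$ three-parameter linear families, each with $O(X^3)$ members, and we must save more than a factor $X$ in each. Within a family we sort the forms by the position of $x/y$, where $(x,y)$ is a large solution. We show that the forms belonging to a short interval lie on a surface of bounded degree. We then cut this surface into curves, and save a square root on each curve.

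The surface comes from auxiliary polynomials, in the spirit of the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB,HB2}. Two obstacles arise. First, the solution may be exponentially large in $X$, and then the auxiliary polynomial has enormous degree. We deal with this by using two copies of the splitting field of the family and differentiating in only one of them. This device is related to Vojta's treatment of moving targets \cite{Voj} and to the graded Pad\'e approximations of \cite{CC}, and our zero estimate uses Roth's Wronskians \cite{Roth}. Second, for solutions of polynomial size, one auxiliary polynomial merely expresses $x/y$ as an algebraic function of the form. We obtain a second one by passing to the largest interval on which the first exists, an idea akin to the non-divergence argument of Kleinbock and Margulis \cite{KM}.

Section~\ref{prelim} collects the results we quote and disposes of small solutions. Section~\ref{aux} constructs the auxiliary polynomials. Theorems~\ref{main} and~\ref{large} are proved in Section~\ref{proofmain}, and Theorem~\ref{cond} in Section~\ref{abcsec}.

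\section{Preliminaries}\label{prelim}

Throughout, $X$ is sufficiently large and $\eps>0$ is arbitrarily small. Implied constants, and the word ``bounded'', may depend on $n$, $h$ and $\eps$. We write $F(u)=F(u,1)$. We freely use that $H(PQ)\asymp H(P)H(Q)$ for polynomials of bounded degree, and that the same holds for the supremum norm on any box.

\begin{thm}[Baker \cite{Baker}]\label{baker}
If $F$ is irreducible of degree $n\geq3$ and height at most $X$, then every solution $v$ of \eqref{thue} has $\log|v|\leq X^{O(1)}$.
\end{thm}

\begin{thm}[Bombieri--Pila \cite{BP}, Heath-Brown \cite{HB}]\label{curves}
Let $1\leq Y\ll X$.
\begin{enumerate}[{\rm (a)}]
\item An absolutely irreducible plane curve of bounded degree, other than a line, has $O(Y^{1/2}X^\eps)$ integer points in a square of side $Y$.
\item Let $G\in\Z[t,u]$ be irreducible, of bounded degree and height $X^{O(1)}$, with $\deg_uG\geq2$. Then $G(t,\cdot)$ has a rational root for $O(Y^{1/2}X^\eps)$ integers $|t|\leq Y$.
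\end{enumerate}
\end{thm}

\noindent
To obtain (b), make $G$ monic in $u$ by the usual substitution, so that the roots in question become integers of size $X^{O(1)}$, and apply \cite[Theorem~15]{HB}.

\begin{thm}[Waldschmidt--Skoda; see {\cite[Chapter 7]{Wal}}]\label{skoda}
If a nonzero polynomial of degree $D$ vanishes to order at least $M\geq1$ at each point of a finite subset of $\C^r$, then that subset lies on a hypersurface of degree at most $rD/M$.
\end{thm}

The next statement is \cite[Theorem~B]{Faye} with an error term, and we follow the proof given there.

\begin{prop}\label{small}
Let $n\geq6$ and $X\leq U\leq X^n$. The number of forms of height at most $X$ for which \eqref{thue} has a solution of size at most $U$ is
\[
c_{n,h}X^n+O\bigl(X^{n-1/2}+X^{1+\eps}U\bigr).
\]
\end{prop}

\begin{proof}
Each solution is $gv$, with $v=(x,y)$ primitive, $g^n\mid h$ and $F(v)=h/g^n$. The forms vanishing at $v$ make up a lattice of rank $n$, whose covolume is the length of $(x^n,\dots,y^n)$ and which has the basis $(yu-x)u^i$, $0\le i<n$. So the number of forms of height at most $X$ with $F(v)=h/g^n$ is
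\[
\nu(v)X^n+O\bigl((X/|v|)^{n-1}\bigr)
\]
if $|v|\leq X$, and is $O(1)$ otherwise. Here $\nu(v)\ll|v|^{-n}$.

Two non-proportional solutions are shared by $O(X^{n-1})$ forms. Two distinct proportional solutions of one equation are opposite, and opposite solutions occur exactly when $n$ is even. By inclusion--exclusion, the $v$ with $|v|\leq X^{1/8}$ therefore account for $c_{n,h}X^n+O(X^{n-1/2})$ forms. Those with $X^{1/8}<|v|\leq X$ account for $O(X^{n-1/2})$.

Finally let $X<|v|=|y|\leq U$, say. The coefficient $a=F(1,0)$ satisfies $ax^n\equiv h/g^n\pmod y$. Given $a$ and $y$, this leaves $O(X^\eps)$ values of $x$. Hence there are $O(X^{1+\eps}U)$ possible $v$.
\end{proof}

Call a form of height at most $X$ \emph{regular} if it is irreducible over $\Q$ and no $u\in[-1,1]$ satisfies all of
\begin{equation}\label{flat}
|F(u)|\leq X^{1/4},\qquad |F'(u)|\leq X^{1/2},\qquad |F''(u)|\leq X^{3/4}.
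\end{equation}

\begin{lemma}\label{regular}
Let $n\geq6$. All but $O(X^{n-1/4})$ of the forms of height at most $X$ with a solution of size greater than $X^{n-2}$ are regular.
\end{lemma}

\begin{proof}
If \eqref{flat} holds at $u$, then it holds up to constants at the nearest multiple of $X^{-1/4}$. At each of these $O(X^{1/4})$ points it leaves $O(X^{3/2})$ choices for the three lowest coefficients of $F(u)$, once the others are given. This gives $O(X^{n-1/4})$ forms.

There are $O(X^{n-1}\log X)$ reducible forms with no linear factor, $O(X^{n/2+1})$ forms with a primitive linear factor of height above $X^{1/2}$, and $O(X)$ multiples of $n$-th powers. Any other reducible form is $\ell F^*$, where $\ell$ is primitive and linear of height $q\leq X^{1/2}$. At a solution $v$ we have $\ell(v)\mid h$, so $v=v_0+mv_1$ with $\ell(v_1)=0$ and $|v_0|,|v_1|\ll q$. The integer $m$ is a root of $F^*(v_0+mv_1)-h/\ell(v_0)$, a nonconstant integer polynomial of height $O(Xq^{n-2})$. Thus $|v|\ll Xq^{n-1}\leq X^{(n+1)/2}$.
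\end{proof}

From now until the end of Section~\ref{proofmain} we assume $n\geq14$, and put
\[
\kappa=n-\frac1{100},\qquad \lambda_0=\frac{21}{2n}\leq\frac34 .
\]
For $T=X^\tau$ with $\tau\geq n-2$, let $\FF_T$ be the set of regular forms having a solution with
\[
|x|\leq|y|,\qquad \max\bigl(X^{n-2},\,T^{1-1/(200n)}\bigr)<|y|\leq T .
\]
Fix one such solution for each $F\in\FF_T$, and put $\beta=\beta(F)=x/y\in[-1,1]$. Then
\begin{equation}\label{tiny}
|F(\beta)|=|h|\,|y|^{-n}\leq T^{-\kappa}.
\end{equation}
By Theorem~\ref{baker}, only $O(\log X)$ values of $T$ are needed to cover all solutions. By Lemma~\ref{regular} and the symmetry in $x$ and $y$, Theorem~\ref{large} will therefore follow from the bound
\begin{equation}\label{goal}
\#\FF_T\ll X^{n-0.015+\eps},\qquad\text{uniformly in }T.
\end{equation}

\section{Auxiliary polynomials}\label{aux}

\subsection{Linear families of forms}\label{families}

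Let $r\in\{1,3\}$ and $1\leq Y\ll X$. Let $F_0,\dots,F_r\in\Z[u]$ have degree at most $n$, with $F_0$ and $F_1\neq0$ coprime, $H(F_0)\ll X$, and $YH(F_i)\ll X$ for $i\geq1$. For $s=(s_1,\dots,s_r)$ write
\[
F_s=F_0+s_1F_1+\dots+s_rF_r .
\]
Let $\lambda_0\leq\lambda\leq n$ and $0\leq c\leq 2n$, and let $J\subset[-1,1]$ be an interval with midpoint $\beta_0$ and length $X^{-\lambda}$. We consider a nonempty set $\Sigma$ of points $s\in\Z^r$ such that
\[
|s_i|\leq Y,\qquad F_s\in\FF_T,\qquad \beta(F_s)\in J,\qquad Y|F_1(\beta(F_s))|\gg X^{1-c}.
\]
We assume throughout this section that
\begin{equation}\label{margin}
\mm:=\frac{2\kappa\lambda}{9r}-c-\frac r{r+1}\geq\frac1{40}.
\end{equation}

We shall use $w=F_s(u)$ as a coordinate in place of $s_1$:
\begin{equation}\label{subst}
s_1=\frac{w-F_0(u)-\sum_{i\geq2}s_iF_i(u)}{F_1(u)} .
\end{equation}
In $\Q(s)[u]$ the polynomial $F_s$ is irreducible of degree $n$, because this is true of one of its specializations. It does not divide $F_1$. This gives the following observation.

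\begin{lemma}\label{liouville}
Let $G\in\Z[s,u]$ be nonzero, of total degree $e$ in $s$ and degree $\sigma$ in $u$. Then $F_1^eG$ is a nonzero integer polynomial in $u,w,s_2,\dots,s_r$, and it is divisible by $w^b$ only if $b\leq\sigma/n$.
\end{lemma}

For $P\in\R[s,u]$ of degree at most $D$ in $s$, put $z_i=s_i/Y$ for $i\geq2$, and use \eqref{subst} to define the polynomial
\[
P^\natural(u,w,z)=\bigl(X^{c-1}YF_1(u)\bigr)^DP(s,u).
\]
Expand it in the monomials $(u-\beta_0)^jw^bz^\iota$. The coefficient of such a monomial, multiplied by $X^{-\lambda j}T^{-\kappa b}$, will be called a \emph{weighted coefficient} of $P$ with \emph{label} $(j,b)$. Each label occurs at most $\binom{D+r-1}{r-1}$ times. If $P=s^\mu u^k$ with $k$ bounded, then
\begin{equation}\label{entries}
\text{all coefficients of $P^\natural$ are at most }e^{O(D)}X^{|\mu|+cD}.
\end{equation}

\subsection{Construction of a first polynomial}

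Let $d$ be a large integer depending only on $n$, and put
\[
D=\Bigl\lceil\frac{9rd\tau}{2\kappa\lambda}\Bigr\rceil .
\]

\begin{lemma}\label{volume}
Consider finitely many real linear forms in $p_1,\dots,p_N$, each carrying a label $(j,b)\in\Z_{\geq0}^2$. Suppose that each label is used at most $m$ times, where $N/m\geq dD/r$. Suppose also that in a form with label $(j,b)$ the coefficient of $p_k$ has absolute value at most $\Gamma_kX^{-\lambda j}T^{-\kappa b}$. Let $\Gamma$ be the geometric mean of the $\Gamma_k$. Then the region in $\R^N$ where all the forms have absolute value at most
\[
Z=N^2\,\Gamma X^{\lambda}T^{\kappa-2d}
\]
has volume at least $2^N$. In particular it contains a nonzero integer point.
\end{lemma}

\begin{proof}
We may assume that the forms have rank $N$, since otherwise the volume is infinite. Choose $N$ of them whose determinant $\Delta$ is largest in absolute value. By Cramer's rule, every form is a combination of these with coefficients in $[-1,1]$. So the volume is at least $(2Z/N)^N/|\Delta|$.

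Put $\omega=\kappa\tau$. At most $(W+\lambda+\omega)^2/(2\lambda\omega)$ labels satisfy $\lambda j+\omega b\leq W$. Hence the $i$-th smallest value of $\lambda j+\omega b$ among the chosen forms is at least $(2\lambda\omega i/m)^{1/2}-\lambda-\omega$. The mean of these values is at least
\[
\tfrac23(2\lambda\omega N/m)^{1/2}-\lambda-\omega\geq 2d\tau-\lambda-\omega .
\]
Thus $|\Delta|\leq N!\,(Z/N^2)^N\leq(Z/N)^N$. The last assertion is Minkowski's theorem.
\end{proof}

The mean of $|\mu|$ over the monomials $s^\mu$ of degree at most $D$ is $rD/(r+1)$. Also $d\tau\geq 2\kappa\lambda(D-1)/(9r)$, and $\tau\ll D/d$ with a constant independent of $d$. We may therefore fix $d$ so large that
\begin{equation}\label{Zbound}
\Gamma\leq e^{O(D)}X^{(c+r/(r+1))D},\quad N\ll D^r\qquad\Longrightarrow\qquad T^dZ\leq X^{-(\mm-1/100)D},
\end{equation}
and so that $D>100n$ always holds.

\begin{prop}\label{first}
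Let $V$ be the space of real polynomials of degree at most $D$ in $s$ and at most $d$ in $u$. The set of $P\in V$ whose weighted coefficients are all at most $T^{-d}X^{-(\mm-1/100)D}$ in absolute value has volume at least $2^{\dim V}$.

If $\tau$ is bounded, then some nonzero $P\in\Z[s,u]$ of bounded degree and height $X^{O(1)}$ vanishes at $(s,\beta(F_s))$ for every $s\in\Sigma$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{volume} with $N=(d+1)\binom{D+r}r$ and $m=\binom{D+r-1}{r-1}$, using \eqref{entries} and \eqref{Zbound}. This proves the first claim.

Now let $\tau$, and hence $D$, be bounded, and take a nonzero integer $P$ in the set. By \eqref{tiny}, for $s\in\Sigma$ the integer $y^dP(s,x/y)$ is $O(X^{-D/100})$, so it is zero. Putting $w=F_s(u)$ in $P^\natural$ shows that $F_1^DP$, and hence $P$, has height $X^{O(1)}$.
\end{proof}

\subsection{Forms with very large solutions lie on a hypersurface}

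\begin{prop}\label{huge}
There is a constant $\tau_0$ such that, if $\tau\geq\tau_0$, then $\Sigma$ lies on a hypersurface in $\C^r$ whose degree is bounded independently of $\tau$.
\end{prop}

\begin{proof}
No implied constant in this proof depends on $\tau$. Since $D\gg\tau$, we may take $D$ larger than any of these constants.

\smallskip\noindent\emph{Step 1: the splitting field.}
Let $\K$ be the splitting field of $F_s(u)$ over $\Q(s)$, let $\alpha_1,\dots,\alpha_n$ be the roots, and let $f\in\Z[s]$ be the leading coefficient. Let $k_0$ be the algebraic closure of $\Q$ in $\K$, and put $g=[\K:\Q(s)]$ and $g_0=[\K:k_0(s)]$.

Call $a\in\K$ \emph{tame} if it is integral over $\Z[s]$ and all its conjugates, viewed as algebraic functions of $s\in\C^r$, are at most $X^{O(1)}(1+|s|)^{O(1)}$. Bounded sums and products of tame elements are tame, as are their conjugates. By Cauchy's estimates, a tame element of $\Q(s)$ is an integer polynomial of bounded degree and height $X^{O(1)}$. Likewise a tame element of $k_0(s)$ is a polynomial of bounded degree with tame coefficients in $k_0$. The $f\alpha_i$ are tame, and some combination $\theta$ of them with bounded integer coefficients generates $\K$ over $\Q(s)$.

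Let $\LL$ be an intermediate field, and let $\vartheta$ and $a\in\LL(\vartheta)$ be tame. Lagrange interpolation over the conjugates of $\vartheta$ over $\LL$ gives
\begin{equation}\label{lagrange}
\Delta_\vartheta\, a=\sum_{0\leq l<[\LL(\vartheta):\LL]}a_l\vartheta^l,\qquad a_l\in\LL\text{ tame},
\end{equation}
where $\Delta_\vartheta\in\Z[s]$ is the discriminant of the minimal polynomial of $\vartheta$ over $\Q(s)$. Put $\Delta=f^d\Delta_\theta\Delta_{f\alpha_1}$. We may discard the points of $\Sigma$ with $\Delta=0$.

\smallskip\noindent\emph{Step 2: the auxiliary function.}
We seek
\[
P=\sum p_{k,\mu,l,\nu,j}\;\theta^ks^\mu\otimes\theta^ls^\nu u^j\ \in\ \K\otimes_{k_0}\K[u]
\]
with integer coefficients, where $k<g$, $|\mu|\leq D$, $l<g_0$, $|\nu|\leq D_0$ and $j\leq d$. Here $D_0$ is a constant to be chosen. The left factors are linearly independent over $\Q$ and the right factors over $k_0$. So $P\neq0$ unless all its coefficients vanish. Their number is
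\[
N=gg_0(d+1)\binom{D+r}r\binom{D_0+r}r .
\]

Fix $i\in\{1,\dots,n\}$. Expand $\theta^lu^j$ in powers of $u-\alpha_i$, multiply by $f^d$, and apply \eqref{lagrange} with $\LL=k_0(s)$ and $\vartheta=\theta$. Move the resulting constants from $k_0$ to the left factor. There apply \eqref{lagrange} to their products with $\theta^k$, first with $(\LL,\vartheta)=(\Q(s,\alpha_i),\theta)$ and then with $(\Q(s),f\alpha_i)$. We obtain
\begin{equation}\label{expansion}
(\Delta\otimes\Delta)P=\sum_{b,k,l,\nu}\theta^kR_{i,b,k,l,\nu}(s,\alpha_i)\otimes(u-\alpha_i)^b\theta^ls^\nu .
\end{equation}
Now $b\leq d$, $k<g/n$, $l<g_0$ and $|\nu|\leq D_0+C_1$, where $C_1$ does not depend on $D_0$. Each $R_{i,b,k,l,\nu}(s,u)$ is linear in the unknowns. An unknown with index $\mu$ is multiplied in it by $s^\mu$ times an integer polynomial of bounded degree and height $X^{O(1)}$.

Regard the $R_{i,b,k,l,\nu}$ as having degree at most $D_1=D+O(1)$ in $s$. Take their weighted coefficients with labels $(j,0)$, multiply these by $T^{-\kappa b}$, and give them the label $(j,b)$. As $i,k,l,\nu$ vary, each label occurs at most
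\[
m=n\cdot\frac gn\cdot g_0\binom{D_0+C_1+r}r\binom{D_1+r-1}{r-1}
\]
times. If first $D_0$ and then $\tau_0$ are large enough, then $N/m\geq dD/r$. Apply Lemma~\ref{volume} and \eqref{Zbound}, with an extra factor $X^{O(1)}$ in $\Gamma$. Since $\mm-1/100\geq3/200$, we get $P\neq0$ for which all these linear forms are at most $T^{-d}X^{-D/100}$.

\smallskip\noindent\emph{Step 3: its derivatives are small.}
Fix $s^0\in\Sigma$ and put $\beta=\beta(F_{s^0})=x/y$. Let $C$ be a large constant, and let $\mathcal U$ be the complex polydisc of radius $X^{-C}$ about $s^0$. As $\Delta(s^0)$ is a nonzero integer, $|\Delta|\geq1/2$ on $\mathcal U$. So $\theta$ has $g$ holomorphic branches on $\mathcal U$. On each branch the roots $\alpha_i$ are at most $X^{O(1)}$, are at least $X^{-O(1)}$ apart, and vary by at most $X^{-C+O(1)}$. These constants do not depend on $C$. Elements of $k_0$ are constant on each branch. So on each branch $P$ defines a holomorphic function $P(s',s,u)$, with the left factor evaluated at $s'\in\mathcal U$ and the right factor at $s\in\mathcal U$.

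Suppose that
\begin{equation}\label{near}
|s-s^0|\leq\tfrac12X^{-C},\qquad |u-\beta|\leq X^{-C},\qquad |F_s(u)|\leq3T^{-\kappa}.
\end{equation}
On each branch, some $i$ has $|u-\alpha_i(s)|\leq X^{O(1)}T^{-\kappa}$. For every $s'\in\mathcal U$, the root $\alpha_i(s')$ is then within $X^{-C+O(1)}$ of $\beta$. Hence
\[
|\alpha_i(s')-\beta_0|\leq X^{-\lambda},\qquad Y|F_1(\alpha_i(s'))|\gg X^{1-c}.
\]
The point $(s',\alpha_i(s'))$ has $w=0$ and $z\ll1$. Using \eqref{expansion} for this $i$, we get
\[
|P(s',s,u)|\leq e^{O(D)}X^{O(1)}\,T^{-d}X^{-D/100}.
\]

Newton's method shows that $\theta(s+\Delta(s)^2t)\in\Z[s,\theta][[t]]$. Therefore
\[
\Psi_\mu=\frac{\Delta^{2|\mu|}}{\mu!}\,\partial^\mu_{s'}P\Big|_{s'=s}\ \in\ \Z[s,\theta][u].
\]
Let $M=\lfloor\eps_1D\rfloor$, where $\eps_1>0$ is a sufficiently small constant. Let $\Psi=\sum_{|\mu|\leq M}a_\mu\Psi_\mu$, with any integers $0\leq a_\mu\leq g$. By Cauchy's estimates, \eqref{near} implies that on every branch
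\begin{equation}\label{psismall}
|\Psi(s,u)|\leq T^{-d}X^{-D/200}.
\end{equation}

\smallskip\noindent\emph{Step 4: removal of a common factor.}
Write $P=\sum_{k=1}^\rho P_k\otimes\psi_k$ with $\rho$ minimal. The $P_k$ and $\psi_k$ lie in the $k_0$-spans of the left and right factors of Step~2. So $\rho$ and the degrees of the $\psi_k$ are bounded. The $P_k$ are linearly independent over $k_0$.

Let $G\in\K[u]$ be the monic greatest common divisor of the $\psi_k$, and put $\chi_k=\psi_k/G$. Euclid's algorithm produces $G$, the $\chi_k$, and a relation $\sum A_k\chi_k=1$, with denominators of bounded degree in $s$. After discarding the points of $\Sigma$ on one more hypersurface of bounded degree, we may assume that all these are regular at $s^0$. Then on each branch the values $\chi_k(s^0,\beta)$ are not all zero.

Write $\Nm$ for the norm from $\K$ to $\Q(s)$. Let $G^\flat\in\Z[s][u]$ be the primitive polynomial proportional to $\Nm G$, with degrees $e$ in $s$ and $\sigma$ in $u$. These degrees are bounded, because $G^\flat$ divides $\Nm\psi_1$. We may again assume that the leading coefficient of $G^\flat$ does not vanish at $s^0$. Only the left factors of $P$ have been differentiated, so $G$ divides $\Psi$. By Gauss's lemma,
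\[
Q=\Nm(\Psi)/G^\flat\in\Z[s,u],\qquad \deg_uQ\leq gd-\sigma .
\]

We claim that $Q(s^0,\beta)=0$. In the coordinates $(u,w,s_2,\dots,s_r)$, let $\mathcal D$ be the polydisc centred at the point $(s^0,\beta)$, of radius $2T^{-\kappa}$ in $w$ and $X^{-C'}$ in the other coordinates. Take the constant $C'$ so large that \eqref{near} holds and $F_1(u)\neq0$ on $\mathcal D$. The $w$-disc contains $\{|w|\leq T^{-\kappa}\}$. So Lemma~\ref{liouville} and Cauchy's estimates give
\[
\sup_{\mathcal D}|F_1^eG^\flat|\geq X^{-O(1)}T^{-\sigma}.
\]
As $F_1^eG^\flat$ is a polynomial of bounded degree in these coordinates, the same lower bound holds for the geometric mean of its absolute value over the distinguished boundary of $\mathcal D$. Since $\log|Q|$ is plurisubharmonic, \eqref{psismall} yields
\[
|Q(s^0,\beta)|\leq X^{O(1)}T^{\sigma}\bigl(T^{-d}X^{-D/200}\bigr)^g<T^{-(gd-\sigma)}.
\]
But $y^{gd-\sigma}Q(s^0,\beta)$ is an integer and $|y|\leq T$. This proves the claim.

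\smallskip\noindent\emph{Step 5: the Wronskian.}
We have shown that the product of $(\Psi/G)(s^0,\beta)$ over the $g$ branches is zero for all integers $0\leq a_\mu\leq g$. It is a product of $g$ linear forms in the $a_\mu$, so one of these forms vanishes identically. On the corresponding branch, the nontrivial linear combination
\[
\sum_k\chi_k(s^0,\beta)\,P_k(s')
\]
vanishes to order greater than $M$ at $s'=s^0$.

The field $k_0$ is the field of constants of $\K$, and the $P_k$ are independent over it. So some generalized Wronskian $W=\det(\partial^{\mu_l}P_k)$, with all $|\mu_l|<\rho$, is nonzero. It does not depend on $s^0$, and on the branch just found it vanishes at $s^0$ to order greater than $M-\rho$. Consequently $\Nm(\Delta^{2\rho^2}W)$ is a nonzero polynomial in $s$ of degree $O(D)$ that vanishes to order $\gg D$ at every remaining point of $\Sigma$. Theorem~\ref{skoda} completes the proof.
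\end{proof}

\section{Proof of Theorems \ref{main} and \ref{large}}\label{proofmain}

We prove \eqref{goal}. Subsection~\ref{linesec} bounds the number of forms of $\FF_T$ on a line. Subsection~\ref{slicesec} introduces the three-parameter families, and Subsection~\ref{surfsec} bounds the number of forms on surfaces inside them. Proposition~\ref{huge} supplies such surfaces when $\tau\geq\tau_0$, and Subsection~\ref{secondsec} supplies them when $\tau<\tau_0$. The estimates are combined in Subsection~\ref{endsec}.

\subsection{A line contains few forms with a large solution}\label{linesec}

\begin{prop}\label{line}
Let $J\subset[-1,1]$ be an interval of length at most $X^{-\lambda_0}$. On a line segment containing at most $Y'$ integral forms, there are $O(Y'^{1/2}X^\eps)$ forms $F\in\FF_T$ with $\beta(F)\in J$.
\end{prop}

\begin{proof}
We may assume that there are at least two such forms. Write them as $F_t=F_0+tF_1$ with $t\in\Z$, where $F_0$ is one of them and $F_1$ is primitive. Let $Y\leq Y'$ be the largest $|t|$ that occurs, so that $YH(F_1)\leq2X$.

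If $F_0$ is proportional to $F_1$, there are $O(1)$ forms, since the content of each divides $h$. Otherwise $F_1$ is coprime to each of our irreducible forms. The resultant is then a nonzero integer, and \eqref{tiny} gives $|F_1(\beta)|\gg X^{1-2n}$. At the cost of a factor $O(\log X)$, we may assume that $Y|F_1(\beta)|\asymp X^{1-c}$ for a fixed $c\in[0,2n]$.

If $c\leq7/4$, take $\lambda=\lambda_0$. If $c>7/4$, take $\lambda=(c-1/4)/2$. In the second case each $\beta$ satisfies $F_0(\beta)\ll X^{1-c}$. Since $F_0$ is regular, the subset of $[-1,1]$ defined by this inequality is a union of $O(1)$ intervals, on each of which either $|F_0'|>X^{1/2}$ throughout or $|F_0''|>X^{3/4}$ throughout. These intervals have length $O(X^{-\lambda})$. In both cases, then, the numbers $\beta$ lie in $O(1)$ intervals of length $X^{-\lambda}$. Moreover \eqref{margin} holds with $r=1$, since $\mm$ is respectively at least
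\[
\frac{7\kappa}{3n}-\frac94\qquad\text{and}\qquad\frac{\kappa}{6}-\frac94 .
\]

If $\tau\geq\tau_0$, Proposition~\ref{huge} leaves $O(1)$ values of $t$. So let $\tau<\tau_0$. By Proposition~\ref{first}, we may assume that $G(t,\beta)=0$ for a fixed irreducible $G\in\Z[t,u]$ of bounded degree and height $X^{O(1)}$. The case $\deg_uG=0$ is trivial, and the case $\deg_uG\geq2$ is Theorem~\ref{curves}(b).

There remains $G=q(t)u-p(t)$, with $p$ and $q$ coprime. Then $(x,y)=\varrho\cdot(p(t),q(t))$, where $\varrho=\pm\gcd(x,y)/\gcd(p(t),q(t))$. The numerator divides $h$, and the denominator divides a fixed nonzero integer of size $X^{O(1)}$. At the cost of a factor $X^\eps$ we may therefore fix $\varrho$. Put $v(t)=\varrho\cdot(p(t),q(t))$. The equation $F_t(v(t))=h$ has $O(1)$ roots unless it is an identity, so suppose that it is one. We treat this case by differentiating, following the idea of Osgood \cite{Osg}.

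Sort our integers $t$ into classes according to the following data:
\begin{itemize}
\item the power of two $U$ with $U\leq|y|<2U$;
\item the connected component of $\{t\in\R:|v(t)|\leq2U\}$ containing $t$;
\item for each prime $\ell$ dividing the denominator of $\varrho$, the disc containing $t$, among the $O(1)$ disjoint discs that make up $\{t\in\C_\ell:|t|_\ell\leq1,\ |v(t)|_\ell\leq1\}$.
\end{itemize}
There are $O(X^\eps)$ classes. It suffices to show that no class has five members.

Let $t$ and $t+a$ be distinct members of a class. The polynomial $z\mapsto v(t+az)$ has integer coefficients and is $O(U)$ on $[0,1]$. So $(x',y')=av'(t)$ is an integer vector of size $O(U)$. Also $H(aF_1)\leq2X$. Let $A$ and $B$ be the two partial derivatives of the binary form $F_t$. Differentiating the identity shows that
\[
\Theta(u)=x'A(u)+y'B(u)+yaF_1(u)
\]
vanishes at $u=x/y$. Hence $h\Theta=(yu-x)R$ with $R\in\Z[u]$ and $H(R)\ll X$. That is,
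\[
hx'A+hy'B+xR+y(haF_1-uR)=0 .
\]
The four polynomials $A$, $B$, $R$, $haF_1-uR$ have height $O(X)$. If they had rank $3$, Cramer's rule would give $y\ll X^3$, which is false. As $A$ and $B$ are independent, they therefore span the other two. So $F_1$ lies in
\[
\mathcal T(F_t):=\operatorname{span}(A,B,uA,uB).
\]

Suppose this happens for five values of $t$. The $5\times5$ minors formed from $F_1,A,B,uA,uB$ have degree at most $4$ in $t$, so they vanish identically. Let $\Pi$ be the complex pencil spanned by the binary forms $F_0$ and $F_1$. By Euler's identity and continuity, $\dim(\Pi+\mathcal T(F))\leq4$ for every $F\in\Pi$.

If a nonzero $F\in\Pi$ has a multiple root, then all of $\mathcal T(F)$ vanishes there, whereas $\Pi$ has no base point. So $\dim\mathcal T(F)\leq3$. The partial derivatives of $F$ then have a common factor of degree at least $n-2$, which means that $F$ has at most two distinct roots. Thus each branch point of the map $F_0/F_1$ contributes $n-2$ or $n-1$ to the total ramification $2n-2$. As $n>4$, there are exactly two, and both are totally ramified.

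It follows that $\Pi$ is spanned by the $n$-th powers of two linear forms $\ell_1,\ell_2$, and the identity reads
\[
a_1(t)\,\ell_1(v(t))^n+a_2(t)\,\ell_2(v(t))^n=h,
\]
with nonzero $a_1,a_2$ of degree at most $1$. If $v$ had degree $e\geq1$, the Mason--Stothers theorem would give $ne\leq2e+1$, which is impossible. So $v$ is constant. But then $F_1(v)=0$, contrary to the lower bound for $|F_1(\beta)|$.
\end{proof}

\subsection{Construction of the three-parameter families}\label{slicesec}

Put
\[
K=\lceil n/3\rceil,\qquad \varphi(u)=u^K+(K+1)u,\qquad \gamma=\frac{27K}{8\kappa}>1 .
\]
Then $K\geq5$, $2K<n$, and $\varphi'\asymp1$ on $[-1,1]$. We shall need the inequality
\begin{equation}\label{numerics}
\lambda_0+1.02\,\gamma\leq1.99 .
\end{equation}
Its left side is less than $1.981$ for $n=14$ and less than $1.85$ for $n=15$. For $n\geq16$ it is less than $1.95$, since $K\leq(n+2)/3$. It fails for $n=13$.

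Every form of height at most $X$ can be written uniquely as
\[
F_s=F_0+s_1+s_2\varphi+s_3\varphi^2,
\]
where $F_0\in\Z[u]$ has no terms in $1$, $u^K$ or $u^{2K}$. Here $H(F_0)\ll X$ and $|s_i|\leq Y$, where $Y$ is a suitable constant multiple of $X$. There are $O(X^{n-2})$ choices of $F_0$. Fix one, and let $\Sigma^*$ be the set of $s$ with $F_s\in\FF_T$. To prove \eqref{goal}, it is enough to show that
\begin{equation}\label{goal2}
\#\Sigma^*\ll X^{1.985+\eps}.
\end{equation}

Write $\Sigma^*(J)$ for the set of $s\in\Sigma^*$ with $\beta(F_s)\in J$. Section~\ref{aux} applies to it with $r=3$, $F_1=1$ and $c=0$. Indeed, for $\xi\geq0$,
\begin{equation}\label{margin3}
\lambda\geq\lambda_0+\gamma\xi\quad\Longrightarrow\quad
\mm\geq\frac{7\kappa}{9n}-\frac34+\frac{K\xi}4\geq\frac1{40}+\frac{K\xi}4 .
\end{equation}
A \emph{dyadic interval} is one obtained from $[-1,1]$ by repeated bisection. If $J$ has midpoint $\beta_0$ and length $\delta\geq X^{-2}$, then by \eqref{tiny} the set $\Sigma^*(J)$ lies in the slab
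\begin{equation}\label{slab}
|s_2|,|s_3|\leq Y,\qquad F_s(\beta_0)\ll X\delta ,
\end{equation}
whose volume is $O(X^3\delta)$.

\subsection{A collection of surfaces contains few forms with a large solution}\label{surfsec}

\begin{prop}\label{surfaces}
Suppose we are given $M$ dyadic intervals $J$, with lengths between $X^{-2}$ and $X^{-\lambda_0}$. For each of them let $\Sigma_J\subset\Sigma^*(J)$ lie on a surface of bounded degree. Then
\[
\sum_J\#\Sigma_J\ll X^{3/2+\eps}M^{1/2}.
\]
\end{prop}

\begin{proof}
We may assume that all the intervals have the same length $\delta$. For one of them put $\zeta=\varphi(\beta_0)$. Let $\mu_1\leq\mu_2\leq\mu_3$ be the successive minima of $\Z^3$ with respect to the body
\[
|s_2|,|s_3|\leq1,\qquad |s_1+s_2\zeta+s_3\zeta^2|\leq\delta .
\]
Then $\mu_1\geq1$ and $\mu_1\mu_2\mu_3\asymp1/\delta$, so $\mu_2\ll X$. By \eqref{slab}, in a reduced basis and after a translation, the points of $\Sigma_J$ have coordinates $t_i\ll X/\mu_i$.

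For all but $O(1)$ values of $t_1$, the surface cuts out a curve of bounded degree in the $(t_2,t_3)$-plane. This curve contains $O((X/\mu_2)^{1/2}X^\eps)$ points of $\Sigma_J$, by Theorem~\ref{curves}(a) and Proposition~\ref{line}. In each exceptional plane we apply Proposition~\ref{line} to the $O(X/\mu_1)$ lines on which $t_3$ is constant. Put $Q=\mu_1\mu_2$. Since $\mu_2\leq Q$ and $\mu_2\leq\mu_3\ll1/(Q\delta)$, we obtain
\begin{equation}\label{onesurface}
\#\Sigma_J\ll X^{3/2+\eps}\,\frac{\mu_2^{1/2}}{Q}\ll\frac{X^{3/2+\eps}}{(Q+Q^3\delta)^{1/2}} .
\end{equation}

We next count the intervals for which $Q$ lies in a given dyadic range. The cross product of vectors attaining $\mu_1$ and $\mu_2$ is a nonzero $(q,a_1,a_2)\in\Z^3$ with
\[
|q|\leq2Q,\qquad |a_1-q\zeta|\leq2Q\delta,\qquad |a_2-q\zeta^2|\leq2Q\delta .
\]
Since $Q\delta\ll\delta^{1/3}$ is small, $q\neq0$. Suppose $|q|\asymp q_0$. Then $a_1\ll q_0$, and the integer $k=qa_2-a_1^2$ is $O(q_0Q\delta)$. If $a_2\neq0$, then $q$ divides the nonzero integer $a_1^2+k$. If $a_2=0$, then $a_1^2\ll q_0Q\delta$. In either case there are $O(X^\eps q_0(1+q_0Q\delta))$ pairs $(q,a_1)$.

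Each pair confines $\zeta$ to an interval of length $O(Q\delta/q_0)$, and so belongs to $O(Q/q_0)$ intervals $J$. Summing over dyadic $q_0\ll Q$, we find $O(X^\eps(Q+Q^3\delta))$ intervals in the given range. Their number is also at most $M$, and hence at most the geometric mean of these two bounds. Now apply \eqref{onesurface} and sum over the $O(\log X)$ ranges.
\end{proof}

\subsection{Construction of a second polynomial}\label{secondsec}

In this subsection $\tau<\tau_0$, so all degrees are bounded. For an interval $J$ and $P\in\R[s,u]$, let $|P|_J$ be the supremum of $|P|$ on the set
\[
u\in J,\qquad |F_s(u)|\leq T^{-\kappa},\qquad |s_2|,|s_3|\leq Y,
\]
and put $\|P\|_J=T^{\deg_uP}|P|_J$. This set is a box in the coordinates $(u,w,s_2,s_3)$. So $|\cdot|_J$ is multiplicative up to constants, and $|P|_J$ is comparable to the largest weighted coefficient of $P$. An integer polynomial with $\|P\|_J<1$ vanishes at $(s,\beta(F_s))$ for all $s\in\Sigma^*(J)$.

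The next lemma says that an irreducible polynomial which is not too small cannot be the only relation between $s$ and $\beta$.

\begin{lemma}\label{second}
Let $0\leq\xi\leq1.02$, and let $J$ have length $X^{-\lambda}$ with $\lambda_0+\gamma\xi\leq\lambda\leq2$. Let $G\in\Z[s,u]$ be primitive and irreducible, of bounded degrees $e$ in $s$ and $\sigma$ in $u$, and suppose that
\[
\|G\|_J\gg X^{-\xi(Ke+\sigma)} .
\]
Then the points $s\in\Sigma^*(J)$ with $G(s,\beta(F_s))=0$ lie on a surface of bounded degree.
\end{lemma}

\begin{proof}
We may assume that $\sigma\geq1$. Let $V_k$ be the space of real polynomials of degree at most $D-ke$ in $s$ and at most $d-k\sigma$ in $u$, and let $\Lambda_k$ be its integer lattice. It suffices to find, for some $k$, an element of $\Lambda_k$ that is not divisible by $G$ and vanishes at all the points $(s,\beta)$ in question. Eliminating $u$ between it and $G$ then gives the surface.

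Suppose there is none. Then every $P\in\Lambda_k\setminus G\Lambda_{k+1}$ is nonzero at one of our points, where it has absolute value at least $T^{-(d-k\sigma)}$. Since $G$ vanishes there, for every $P'\in V_{k+1}$ we have
\[
T^d\,|G^k(P+GP')|_J\gg\|G\|_J^k\;T^{d-k\sigma}|P+GP'|_J\geq\|G\|_J^k .
\]
Give $V_0$ a Euclidean norm comparable to $T^d|\cdot|_J$. By Gauss's lemma, the $G^k\Lambda_k$ are primitive sublattices of $\Lambda_0$. We have just seen that the nonzero vectors of $G^k\Lambda_k/G^{k+1}\Lambda_{k+1}$ have quotient norm $\gg\|G\|_J^k$. Apply Minkowski's theorem to each quotient and multiply. With $N=\dim V_0$, this gives
\begin{equation}\label{covol}
\operatorname{covol}(\Lambda_0)^{1/N}\gg\|G\|_J^{\bar k},\qquad \bar k=\frac1N\sum_{k\geq1}\dim V_k .
\end{equation}

Put $a=e/(D+3)$, $b=\sigma/(d+1)$ and $t_0=1/\max(a,b)$. Then
\[
\bar k\leq\int_0^{t_0}(1-at)^3(1-bt)\,dt .
\]
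Integrate the derivative of $(1-at)^4(1-bt)$ over $[0,t_0]$, and use $\int_0^{t_0}(1-at)^4\,dt\geq\frac45\int_0^{t_0}(1-at)^3\,dt$. This gives $4(a+b/5)\bar k\leq1$. We have $K\geq5$, and $d\leq D$ because $\tau\geq n-2$ and $\lambda\leq2$. Hence
\[
(Ke+\sigma)\bar k\leq K(D+3)(a+b/5)\bar k\leq K(D+3)/4 .
\]
So the right side of \eqref{covol} is $\gg X^{-\xi K(D+3)/4}$. By Proposition~\ref{first} and \eqref{margin3}, the left side is $\ll X^{-\xi KD/4-3D/200}$. Since $D>100n$, this is a contradiction.
\end{proof}

We now arrange for the hypothesis of Lemma~\ref{second} to hold. Let $\mathcal P$ be the set of nonzero integer polynomials of degree at most $d$ in $u$ and at most $\lceil27d\tau_0/(2\kappa\lambda_0)\rceil$ in $s$. Call a dyadic interval $I$ \emph{good} if $\|P\|_I<1$ for some $P\in\mathcal P$. By Proposition~\ref{first} and Minkowski's theorem, every $\beta(F_s)$ lies in a good interval of length greater than $X^{-\lambda_0}/2$. So these numbers are covered by $O(X^{\lambda_0})$ maximal good intervals $I$. They have disjoint interiors and lengths $|I|\gg X^{-\lambda_0}$.

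For a maximal good interval we have
\begin{equation}\label{notsmall}
\|G\|_I\gg1\qquad\text{for all }G\in\mathcal P .
\end{equation}
Indeed, if $I=[-1,1]$, this follows from Lemma~\ref{liouville}. Otherwise the parent of $I$ is not good, and halving an interval changes the norm by a bounded factor.

For each such $I$ choose $P\in\mathcal P$ with $\|P\|_I<1$. Assign each $s\in\Sigma^*(I)$ to a primitive irreducible factor $G$ of $P$ that vanishes at $(s,\beta(F_s))$. There are $O(1)$ such factors, and they lie in $\mathcal P$.

\begin{lemma}\label{typical}
Let $I$ and $G$ be as above, where $G$ has degrees $e$ in $s$ and $\sigma$ in $u$. There is a set $\mathcal Z\subset\C$ of $O(1)$ points with the following property. If $\xi\geq0$, and an interval $J$ contains a point $\beta\in I$ at distance $\gg X^{-\xi}|I|$ from $\mathcal Z$, then $\|G\|_J\gg X^{-\xi(Ke+\sigma)}$.
\end{lemma}

\begin{proof}
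Write $F_0=f_0+f_1\varphi+f_2\varphi^2$ with $\deg f_i\leq K$ and $H(f_i)\ll X$. Introduce coordinates $(u,w,w_2,w_3)$ by
\[
s_3=w_3-f_2,\qquad s_2=w_2-f_1-\varphi w_3,\qquad s_1=w-f_0-\varphi w_2 .
\]
Then $w=F_s(u)$, as before. In these coordinates $G$ has degree at most $Ke+\sigma$ in $u$.

Replacing $|s_2|,|s_3|\leq Y$ by $|w_2|,|w_3|\leq Y$ changes our norms by bounded factors, since each of these conditions implies the other with $O(Y)$ in place of $Y$. Expand $G$ in monomials in $T^\kappa w$, $w_2/Y$ and $w_3/Y$. Some coefficient $g(u)$ has $\sup_I|g|\asymp|G|_I$. Let $\mathcal Z$ be its set of roots. For $u\in I$ and $z\in\mathcal Z$ we have $|u-z|\ll X^\xi|\beta-z|$. Therefore
\[
|G|_J\gg|g(\beta)|\gg X^{-\xi(Ke+\sigma)}|G|_I ,
\]
and \eqref{notsmall} finishes the proof.
\end{proof}

\subsection{The forms with a large solution are negligible}\label{endsec}

We can now prove \eqref{goal2}. Suppose first that $\tau\geq\tau_0$. Cover $[-1,1]$ by $O(X^{\lambda_0})$ dyadic intervals $J$ with length in $(X^{-\lambda_0}/2,X^{-\lambda_0}]$. By Proposition~\ref{huge}, each $\Sigma^*(J)$ lies on a surface of bounded degree. Proposition~\ref{surfaces} then gives $\#\Sigma^*\ll X^{15/8+\eps}$.

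Now let $\tau<\tau_0$. Each $s\in\Sigma^*$ has been assigned a triple $(I,G,\mathcal Z)$. We distinguish two cases according to the distance from $\beta(F_s)$ to $\mathcal Z$.

\smallskip\noindent\emph{The distance is at least $X^{-1.02}|I|$.}
Split these points into $O(\log X)$ classes, in each of which
\[
\min\bigl(|I|,\operatorname{dist}(\beta,\mathcal Z)\bigr)\asymp X^{-\xi}|I|
\]
for a fixed $\xi\in[0,1.02]$. The numbers $\beta$ of one class lie in a union of $O(X^{\lambda_0})$ intervals of total length $O(X^{-\xi})$. Cover them by dyadic intervals $J$ of the largest length not exceeding $X^{-\lambda_0-\gamma\xi}$. By \eqref{numerics}, this length is at least $X^{-2}$, and the number of intervals needed is
\[
M\ll X^{\lambda_0+(\gamma-1)\xi}\leq X^{0.97}.
\]
Each $J$ is associated with $O(1)$ pairs $(I,G)$. By Lemmas~\ref{typical} and~\ref{second}, the points of the class with $\beta\in J$ lie on a surface of bounded degree. Proposition~\ref{surfaces} bounds their total number by $O(X^{1.985+\eps})$.

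\smallskip\noindent\emph{The distance is less than $X^{-1.02}|I|$.}
These numbers $\beta$ are covered by $O(X^{\lambda_0})$ dyadic intervals $J$, with $|J|\asymp X^{-1.02}|I|$ and total length $O(X^{-1.02})$. Their lengths lie in the range allowed in Proposition~\ref{surfaces}. So the $J$ for which $\Sigma^*(J)$ lies in a plane contribute $O(X^{15/8+\eps})$. For any other $J$, triangulate the convex hull of $\Sigma^*(J)$ using all its points as vertices. Each tetrahedron has volume at least $1/6$, so \eqref{slab} gives $\#\Sigma^*(J)\ll X^3|J|$. These $J$ contribute $O(X^{1.98})$ in all.

\smallskip
This proves \eqref{goal2}, hence \eqref{goal} and Theorem~\ref{large}. Theorem~\ref{main} follows from Theorem~\ref{large} and Proposition~\ref{small} with $U=X^{n-2}$. \qed

\section{Proof of Theorem \ref{cond}}\label{abcsec}

Let $E$ be a number field and let $t\in E\setminus\{0,1\}$. Write $\hgt(t)$ for the absolute logarithmic height, and put
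\[
\mathcal R_E(t)=\frac1{[E:\Q]}\Bigl(\log|\disc E|+\sum_{\mathfrak p}\log N\mathfrak p\Bigr),
\]
where the sum is over the primes at which $t$ or $1-t$ is not a unit. The hypothesis of Theorem~\ref{cond} is that, for every $b$ and every $\eps>0$,
\begin{equation}\label{abc}
\hgt(t)\leq(1+\eps)\mathcal R_E(t)+O_{b,\eps}(1)\qquad\text{whenever }[E:\Q]\leq b .
\end{equation}
According to \cite[\S1.2]{Chu}, a formal proof of a statement implying \eqref{abc} has been reported. We have not checked this, and we treat \eqref{abc} as a hypothesis. We follow Chudnovsky's method for bounding solutions, and use the following case of \cite[Theorem~4(a)]{Chu}.

\begin{thm}[Chudnovsky]\label{chud}
Let $\theta_a,\theta_b,\theta_c$ be distinct roots of a monic irreducible integer polynomial of degree $n$ and discriminant $\Delta$. Put $t_{abc}=(\theta_b-\theta_c)/(\theta_a-\theta_c)$ and $E=\Q(\theta_a,\theta_b,\theta_c)$. Then $\mathcal R_E(t_{abc})\leq\frac3n\log|\Delta|$.
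\end{thm}

Let $n\geq6$, and let $F(u)=f\prod(u-\alpha_i)$ be irreducible of height at most $X$. Let $(x,y)$ be a solution of \eqref{thue} with $|x|\leq|y|$. After replacing $h$ by a divisor, we may assume that it is primitive. Choose integers with $xy'-x'y=1$, and put
\[
L_i=x-\alpha_iy,\qquad \theta_i=-h(x'-\alpha_iy')/L_i .
\]
The $\theta_i$ are the roots of a monic irreducible integer polynomial of discriminant $h^{(n-1)(n-2)}\disc F$, and $\theta_i-\theta_j=\pm h(\alpha_i-\alpha_j)/(L_iL_j)$.

Let $\alpha_1$ be a root nearest to $x/y$. Then $\alpha_1\ll1$, and $|L_i|\geq\frac12|y|\,|\alpha_1-\alpha_i|$. Since $f\prod L_i=h$, it follows that $|L_1|^{-1}\gg|y|^{n-1}|F'(\alpha_1)|$.

The Galois group permutes the triples $(a,b,c)$. So the mean of $\hgt(t_{abc})$ over all triples is at least the mean of $\max(0,-\log|t_{abc}|)$. Keep only the triples with $a=1$, which form a proportion $1/n$ of the whole. By \eqref{abc} and Theorem~\ref{chud}, the mean of
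\[
-\log|t_{1bc}|=\log\frac{|\alpha_1-\alpha_c|\,|L_b|}{|\alpha_b-\alpha_c|\,|L_1|}
\]
over distinct $b,c\neq1$ is at most $(3+\eps)\log|\disc F|+O(1)$. Evaluating this mean, in which the powers of $f$ cancel, and inserting the bound for $L_1$, we obtain
\[
n\log|y|+\frac n{n-2}\log|F'(\alpha_1)|\leq\Bigl(3+\frac1{(n-1)(n-2)}+\eps\Bigr)\log|\disc F|+O(1).
\]

Now use $\disc F\ll X^{2n-4}|F'(\alpha_1)|^2$, and then $F'(\alpha_1)\ll X$. The result is
\[
|y|\ll X^{6-7/n+\eps}.
\]
For $n\geq6$ we have $6-7/n\leq n-7/6$. So no irreducible form of height at most $X$ has a solution of size greater than $U=X^{n-11/10}$. By Lemma~\ref{regular}, at most $O(X^{n-1/4})$ reducible forms have one. Proposition~\ref{small} with this $U$ now gives \eqref{asymp}. \qed

\begin{thebibliography}{99}

\bibitem{Akh} {\sc S.~Akhtari}, \textit{A positive proportion of locally soluble quartic Thue equations are globally insoluble}, Math. Proc. Cambridge Philos. Soc. 173 (2022), 333--348.

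\bibitem{AB} {\sc S.~Akhtari and M.~Bhargava}, \textit{A positive proportion of Thue equations fail the integral Hasse principle}, Amer. J. Math. 141 (2019), 283--307.

\bibitem{Baker} {\sc A.~Baker}, \textit{Contributions to the theory of Diophantine equations I}, Philos. Trans. Roy. Soc. London Ser. A 263 (1968), 173--191.

\bibitem{Ben} {\sc P.~Bengoechea}, \textit{Thue equations that simultaneously fail the Hasse principle}, {\tt arXiv:2607.05234}.

\bibitem{Bha} {\sc M.~Bhargava}, \textit{Most hyperelliptic curves over $\Q$ have no rational points}, {\tt arXiv:1308.0395}.

\bibitem{BP} {\sc E.~Bombieri and J.~Pila}, \textit{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.

\bibitem{CK} {\sc S.~Chan and P.~Koymans}, \textit{Counting elliptic curves by discriminant}, {\tt arXiv:2611.31390}.

\bibitem{CC} {\sc D.~V.~Chudnovsky and G.~V.~Chudnovsky}, \textit{Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions}, Lecture Notes in Math. 1135, Springer, 1985, 9--51.

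\bibitem{Chu} {\sc G.~V.~Chudnovsky}, \textit{The number of solutions of Thue equations of large discriminant}, {\tt arXiv:2612.21151}.

\bibitem{DM} {\sc R.~Dietmann and O.~Marmon}, \textit{Random Thue and Fermat equations}, Acta Arith. 167 (2015), 189--200.

\bibitem{Faye} {\sc B.~Faye}, \textit{Thue equations over $\Q$ and imaginary quadratic fields: small solutions, failures of the integral Hasse principle and the $100\%$ conjecture on average}, {\tt arXiv:2612.07466}.

\bibitem{HB} {\sc D.~R.~Heath-Brown}, \textit{Counting rational points on algebraic varieties}, in: Analytic number theory, Lecture Notes in Math. 1891, Springer, 2006, 51--95.

\bibitem{HB2} {\sc D.~R.~Heath-Brown}, \textit{Sums and differences of three $k$th powers}, J. Number Theory 129 (2009), 1579--1594.

\bibitem{KM} {\sc D.~Y.~Kleinbock and G.~A.~Margulis}, \textit{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998), 339--360.

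\bibitem{Osg} {\sc C.~F.~Osgood}, \textit{An effective lower bound on the ``Diophantine approximation'' of algebraic functions by rational functions}, Mathematika 20 (1973), 4--15.

\bibitem{Roth} {\sc K.~F.~Roth}, \textit{Rational approximations to algebraic numbers}, Mathematika 2 (1955), 1--20.

\bibitem{Voj} {\sc P.~Vojta}, \textit{Roth's theorem with moving targets}, Amer. J. Math. 118 (1996), 1109--1114.

\bibitem{Wal} {\sc M.~Waldschmidt}, \textit{Nombres transcendants et groupes alg\'ebriques}, Ast\'erisque 69--70 (1979).

\bibitem{Claim} \textit{Almost all binary forms of degree $\geq3$ fail to represent a fixed integer}, preprint, {\tt arXiv:2509.09934}.

\end{thebibliography}
\end{document}
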